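\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tphi}{\widetilde{\phi}}
\allowdisplaybreaks

\begin{document}

\title[KdV structure and Landau damping for warm ions]{Ionic KdV structure and Landau damping\\ in warm collisionless plasmas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ion-acoustic waves of amplitude $\eps$ and wavelength $\eps^{-1/2}$ for the one-dimensional Vlasov-Poisson system with the linearized Boltzmann relation. The known derivations of the Korteweg-de Vries equation from this system, or from its weakly collisional version, need an ion temperature $T=O(\eps^2)$. We remove this cold-ions assumption. We derive a KdV equation with kinetic coefficients, at temperatures up to order one, around even monotone equilibria that have few ions near or above the sound speed. The result holds in the energy space and is uniform down to $T=0$.

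For Maxwellian ions we show that KdV breaks down at temperatures of order $1/\log(1/\eps)$, and that it does so in two stages. Write $T=\theta/\log(1/\eps)$. If $\theta<1/4$, the KdV limit holds. If $1/3<\theta<1$, ion trapping produces undamped waves with asymptotically equal data and different evolutions, so that no limit equation holds in the energy space. If $\theta>1$, Landau damping removes every long wave in a time-averaged sense, and the constant $1$ is sharp. The main tool is a modulated energy-Casimir functional with a phase-space weight.
\end{abstract}

\subjclass[2020]{35Q83, 35Q53, 35B35, 82D10}
\keywords{Vlasov-Poisson system, Korteweg-de Vries equation, warm ions, longwave limit, Landau damping, trapped particles, energy-Casimir method}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns long waves in a one-dimensional collisionless plasma. The ion distribution $f(t,x,v)\ge0$ and the electric potential $\phi(t,x)$, with $x,v\in\R$, satisfy
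\begin{equation}\label{VP}
\left\{\begin{aligned}
&\pa_tf+v\pa_xf-\pa_x\phi\,\pa_vf=0,\\
&-\pa_x^2\phi=\rho-(1+\phi),\qquad \rho=\int_\R f\,dv.
\end{aligned}\right.
\end{equation}
Here $1+\phi$ is the linearized Boltzmann density of electrons of unit temperature. At spatial infinity $f$ is an equilibrium $\mu(v)$ of temperature $T=\int v^2\mu\,dv$. The system \eqref{VP} is the Vlasov-Poisson-Landau (VPL) system of Duan-Li-Yang-Yang \cite{DLYY} with collision frequency $\nu=0$, integrated over the transverse velocities.

Let $c$ be the sound speed. In the Gardner-Morikawa variables
\begin{equation}\label{GM}
X=\eps^{1/2}(x-ct),\qquad \tau=\eps^{3/2}t,
\end{equation}
one expects $\phi\approx\eps U(\tau,X)$, where $U$ solves a Korteweg-de Vries (KdV) equation \cite{WT}. For the Euler-Poisson system this was proved in \cite{GP,LLS}. At the kinetic level, Han-Kwan \cite{HK} proved it for \eqref{VP} on the torus when $T=o(\eps^2)$. For the VPL system, \cite{DLYY} treats $T\sim\eps^2$ and $\eps^{3/2}\lesssim\nu\lesssim\eps^{1/2}$. The only kinetic result for warm ions that we know is \cite{DYY}, where strong collisions force fluid behavior. The authors of \cite{DLYY} note that Landau damping may take over when collisions are much weaker, and they leave that regime open.

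Landau damping is caused by ions that move at the sound speed, so its strength is governed by the temperature. In linear theory its rate at wave number $k$ is proportional to $|k\mu'(c)|$; see \cite{FG}. For the Maxwellian
\begin{equation}\label{Max}
\mu(v)=(2\pi T)^{-1/2}e^{-v^2/2T},\qquad T=\frac{\theta}{\log(1/\eps)},
\end{equation}
we have $|\mu'(c)|=\eps^{1/(2\theta)+o(1)}$. Linear theory thus predicts one transition, at $\theta=1/2$, where a nonlocal damping term of Ott-Sudan type \cite{OS} would enter the KdV equation. We show that the nonlinear picture in the energy space is different. It has three regimes.

\begin{itemize}
\item[(a)] \emph{KdV regime.} If $\theta<1/4$, and at all lower temperatures, the KdV limit holds (Theorem \ref{thmKdV} and Corollary \ref{corMax}).
\item[(b)] \emph{Trapping regime.} If $1/3<\theta<1$, there are undamped waves of arbitrary depth, width and speed whose data are asymptotically those of a KdV wave (Theorem \ref{thmTrap}). Neither KdV nor any damped version of it is valid in the energy space.
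\item[(c)] \emph{Damping regime.} If $\theta>1$, no long wave persists, in any frame and at any time (Theorem \ref{thmDamp}).
\end{itemize}

We add three comments.

\begin{itemize}
\item Theorem \ref{thmKdV} is not restricted to Maxwellians or to small temperatures. It applies to a fixed compactly supported equilibrium whose sound speed exceeds all particle speeds. Under mild regularity assumptions this condition is also necessary, apart from one borderline case (Corollary \ref{corFix}).
\item The solutions are global, and their data need no regularity. The KdV profile may be large.
\item We do not decide the range $1/4\le\theta\le1/3$ or the value $\theta=1$, and we do not treat $\nu>0$.
\end{itemize}

Section \ref{secMain} derives the KdV equation, states the theorems and explains the method. Section \ref{secPre} contains the basic inequalities. The three regimes are treated in Sections \ref{secEnergy}, \ref{secDamp} and \ref{secTrap}. The appendix solves the Cauchy problem.

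\section{Main results}\label{secMain}

\subsection{Equilibria and energy}
An \emph{equilibrium} is a continuous even function $\mu\ge0$ that is nonincreasing on $[0,\infty)$, with $\int\mu\,dv=1$ and $\sup\langle v\rangle^6\mu<\infty$. For $y>0$ put
\[
r(y)=\sup\{s:\mu(s)>y\},\quad \Gamma(y)=\tfrac12r(y)^2\qquad\text{if }y<\mu(0),
\]
and $r(y)=0$, $\Gamma(y)=T\log(\mu(0)/y)$ if $y\ge\mu(0)$. Then $\mu(s)>y$ if and only if $|s|<r(y)$. For $f\ge0$ and $s\in\R$ define
\begin{equation}\label{defe}
e(f,s)=\int_{\mu(s)}^f\Big(\frac{s^2}2-\Gamma(y)\Big)dy
=\frac{s^2}{2}f-\int_0^f\Gamma\,dy+\int_{|s|}^\infty s'\mu(s')\,ds'.
\end{equation}
The first expression gives $e\ge0$, and the second gives
\begin{equation}\label{dse}
\pa_se(f,s)=s\,(f-\mu(s)).
\end{equation}
For a Maxwellian, $e=T\{f\log(f/\mu)-f+\mu\}$ is the usual relative entropy density. The \emph{energy} is
\[
\CE=\iint e(f,v)\,dv\,dx+\frac12\|\phi\|_{H^1}^2,\qquad \phi=K*(\rho-1),\quad K(x)=\tfrac12e^{-|x|}.
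\]

\begin{proposition}\label{propCauchy}
Let $f_0\ge0$ be measurable, with $\sup\langle v\rangle^6f_0<\infty$ and finite energy. Then \eqref{VP} has a unique solution for $t\in\R$ such that $f$ is constant along characteristics and $\langle v\rangle^6f$ is bounded on bounded time intervals. Its energy is conserved.
\end{proposition}

The word \emph{solution} always refers to this class. A wave with the scaling \eqref{GM} has $\CE\sim\eps^{3/2}$. We denote the rescaled potential by
\[
\Phi(t,X)=\eps^{-1}\phi(t,ct+\eps^{-1/2}X).
\]

\subsection{Formal derivation of the KdV equation}
Fix $b,d>0$ and an even function $\chi\in C_c^\infty(-b-2d,b+2d)$ with $0\le\chi\le1$ and $\chi=1$ on $[-b-d,b+d]$. For $c\ge b+3d$ set
\begin{equation}\label{In}
I_n(c)=\int\mu(s)\,\pa_s\Big(\frac{\chi(s)}{(c-s)^n}\Big)ds,\qquad \vartheta=\int\min\{\mu(s),\mu(b)\}\,ds.
\end{equation}
The number $\vartheta$ measures the tail of fast ions. If $\mu$ is supported in $[-b,b]$, then $\vartheta=0$ and the cutoff plays no role.

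We follow the level curves of $f$. Suppose that $f=\mu(s)$ on the curve $v=u(t,x,s)$. Then the Vlasov equation and the density become
\[
\pa_tu+u\pa_xu+\pa_x\phi=0,\qquad \rho=\int\mu(s)\,\pa_su\,ds.
\]
Take $\phi=\eps U(\tau,X)$ and write $\pa_\tau U=\pa_XY$. Solving the first equation to second order gives $u=s+p$, where
\begin{equation}\label{defp}
p=\eps\frac{U}{c-s}+\eps^2\Big(\frac{Y}{(c-s)^2}+\frac{U^2}{2(c-s)^3}\Big).
\end{equation}
We cut $p$ off by $\chi$ and insert the density in the Poisson equation. The orders $\eps$ and $\eps^2$ give
\begin{equation}\label{disp}
I_1(c)=1,\qquad I_2Y=-\pa_X^2U-\tfrac12I_3U^2.
\end{equation}
The first relation determines the sound speed. The second is the KdV equation
\begin{equation}\label{KdV}
I_2\,\pa_\tau U+I_3\,U\pa_XU+\pa_X^3U=0,\qquad U|_{\tau=0}=U_0.
\end{equation}
As $T\to0$ we have $I_n\to n/c^{n+1}$, and \eqref{KdV} becomes the equation $2U_\tau+3UU_X+U_{XXX}=0$ of \cite{HK,DLYY}.

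We use the following result of Bona-Smith \cite{BS}. For $U_0\in H^6(\R)$, equation \eqref{KdV} has a unique solution in $C(\R;H^6)$. By the conservation laws, $\sup_\tau\|U\|_{H^6}$ is bounded in terms of $\|U_0\|_{H^6}$, uniformly for $I_2,I_3$ in compact subsets of $(0,\infty)$.

\subsection{Approximate solution and relative energy}
Let $c$, $U$, $Y$ satisfy \eqref{disp} and \eqref{KdV}, and put $u=s+\chi(s)p$. For small $\eps$ the map $s\mapsto u(t,x,s)$ has an inverse $v\mapsto V(t,x,v)$. We define
\[
\bar f=\mu(V),\qquad \bar\phi=\eps U(\tau,X),\qquad \tphi=\phi-\bar\phi,
\]
and the \emph{relative energy}
\[
\CH(t)=\iint e(f,V)\,dv\,dx+\frac12\|\tphi\|_{H^1}^2.
\]
For a Maxwellian, the first term is $T$ times the entropy of $f$ relative to $\bar f$.

\subsection{Main theorems}

\begin{theorem}[KdV limit for warm ions]\label{thmKdV}
Fix $b,d,\chi$ as above and $M\ge1$. There are $C,\eps_0>0$, depending only on these, with the following property. Let $\mu$ be any equilibrium such that $I_1(c)=1$ for some $c\in[b+3d,M]$. Let $\|U_0\|_{H^6}\le M$ and $0<\eps\le\eps_0$, and let $f$ be a solution with $\CE\le M\eps^{3/2}$. Then, for all $t\ge0$ and $\tau=\eps^{3/2}t$,
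\begin{equation}\label{mainest}
\|\Phi(t)-U(\tau)\|_{L^2}\le\sqrt2\,\eps^{-3/4}\CH(t)^{1/2}\le Ce^{C\tau}\Big(\eps^{-3/4}\CH(0)^{1/2}+\eps+\frac{\sqrt\vartheta}{\eps}\Big).
\end{equation}
\end{theorem}

Thus the KdV limit holds on every finite $\tau$-interval if $\CH(0)=o(\eps^{3/2})$ and $\vartheta=o(\eps^2)$. The datum $f_0=\bar f(0)$ has $\CH(0)=0$ and, by Lemma \ref{lemApp}, $\CE=O(\eps^{3/2})$.

\begin{corollary}\label{corMax}
Let $\theta<1/4$ and $0<\gamma\le1$ with $\gamma<\frac1{4\theta}-1$. Let $\mu$ be a Maxwellian of any temperature $0<T\le\theta/\log(1/\eps)$. For suitable $b,d$ and small $\eps$, there is a sound speed with $c^2=1+3T+O(T^2)$, and \eqref{mainest} holds with $\eps+\sqrt\vartheta/\eps$ replaced by $\eps^\gamma$.
\end{corollary}

To state the result on damping, call an equilibrium \emph{regular} if $\mu\in C^2$, $\mu''\in L^2\cap L^\infty$, and for some $b\in(0,\infty]$ we have $\mu'<0$ on $(0,b)$ and $\mu=0$ on $[b,\infty)$. For such $\mu$ put
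\[
\Sigma=\int_{-b}^b\frac{-\mu'(s)}{b-s}\,ds\quad\text{if }b<\infty,\qquad \Sigma=0\quad\text{if }b=\infty.
\]

\begin{theorem}[Landau damping of long waves]\label{thmDamp}
Assume one of the following:
\begin{itemize}
\item[(i)] $\mu$ is a Maxwellian with $\theta/\log(1/\eps)\le T\le1$, for a fixed $\theta>1$;
\item[(ii)] $\mu$ is a fixed regular equilibrium with $\Sigma<1$.
\end{itemize}
Consider any family of solutions with $\CE\le M\eps^{3/2}$ and $f_0\le M\mu(0)$, where $M\geq1$ is fixed. Then, for every $g\in L^2(\R)$,
\begin{equation}\label{damp}
\lim_{\eps\to0}\ \sup_{t_0\in\R}\ \eps\int_{t_0}^{t_0+1/\eps}\|g*\Phi(t)\|_{L^\infty}^2\,dt=0.
\end{equation}
\end{theorem}

The norm in \eqref{damp} does not depend on the frame. The averaging time $\eps^{-1}$ is much shorter than the KdV time $\eps^{-3/2}$. Hence $\Phi$ cannot follow any nonzero KdV solution.

\begin{corollary}\label{corFix}
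Let $\mu$ be a fixed regular equilibrium. If $\Sigma>1$, there is a unique sound speed $c>b$, and \eqref{mainest} holds with $\vartheta=0$. If $\Sigma<1$, then \eqref{damp} holds.
\end{corollary}

\begin{theorem}[Trapping regime]\label{thmTrap}
Let $\mu$ be given by \eqref{Max} with $1/3<\theta<1$, and choose $b,d$ with $\sqrt\theta<b<b+3d<1$. There is a speed $c_0=1+O(T)$ with the following property. Let $A,\ell>0$ and $\sigma\in\R$ be arbitrary, and put $U_0(X)=-A\operatorname{sech}^2(\ell X)$. For small $\eps$ there is a solution with
\begin{equation}\label{trapwave}
\phi(t,x)=\eps\,U_0\big(\eps^{1/2}(x-c_0t)-\sigma\tau\big)\qquad\text{for all }t,
\end{equation}
such that $0<f\le\mu(0)$, $\CE=O(\eps^{3/2})$ and $\CH(0)=o(\eps^{3/2})$. Here $\CH(0)$ is formed with the KdV datum $U_0$.
\end{theorem}

\begin{remark}
These waves violate \eqref{damp}, so the condition $\theta>1$ in Theorem \ref{thmDamp} cannot be lowered. They also violate the KdV approximation, since \eqref{KdV} has no negative solitary waves. Moreover, for fixed $U_0$ their data all have vanishing relative energy with respect to the same state $\bar f(0)$, while their evolutions differ with $\sigma$. So in this range, which contains the linear threshold $\theta=1/2$, the datum $U_0$ does not determine the limit.
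\end{remark}

\subsection{Ideas of the proof}

\subsubsection{A weighted Casimir functional}
For cold ions the modulated kinetic energy of \cite{HK} is small. For warm ions it is not, and one has to use a Casimir functional. Han-Kwan and Hauray \cite{HKH} observed that this requires profiles that are symmetric in velocity, and they showed in the quasineutral setting that this leaves only stationary ones. Indeed, $\bar f$ is skewed at order $\eps$. As a result, the time derivative of $\CH$ contains a term of size $\eps\CH$, whereas the KdV time scale only allows $\eps^{3/2}\CH$.

We multiply $e(f,V)$ by a weight $a(t,x,v)=1+O(\eps)$, chosen so that the exchange of energy with the field cancels exactly. The price is a cubic term $\eps\|\pa_x\tphi\|_{L^\infty}\CH$. Positivity of $\rho$ gives a one-sided bound on $\pa_x^2\phi$, and hence $\|\pa_x\phi\|_{L^\infty}\lesssim\CE^{1/3}\lesssim\eps^{1/2}$. This is just enough. No derivative of $f$ is ever estimated.

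\subsubsection{Level sets near the resonance}
To prove damping, we invert free transport at distance $\delta$ from the real axis. The force term then costs two powers of $\delta^{-1}$, which is too much when $\mu'(c)$ is close to $\eps^{1/2}$. We therefore measure each level set of $f$ by the mean displacement of its boundary. The displacement satisfies a transport equation whose nonlinear flux is bounded by the energy density. This costs only one power of $\delta^{-1}$ and leads to the sharp threshold.

\subsection{Related literature}
The energy-Casimir method is classical \cite{HMRW}. The quadratic part of our weighted functional is the Kruskal-Oberman form \cite{KO} for a one-bump profile. Bardos and Besse \cite{BB} used this form, and the description by level curves, to symmetrize the Vlasov-Benney equation for smooth solutions. The treatment of level sets in Section \ref{secDamp} is in the spirit of Brenier's kinetic formulation \cite{Br}, and the shift into the complex plane comes from velocity averaging \cite{GLPS}. A theory of Vlasov equations with rough velocity profiles is developed in \cite{BEH}.

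The waves of Theorem \ref{thmTrap} are built by the method of Bernstein-Greene-Kruskal \cite{BGK}; see \cite{STZ} for a general existence theory. What we add is their energy estimate in the KdV scaling. Lin and Zeng \cite{LZ} related the existence of such waves to the failure of Landau damping at low regularity, in contrast with the theorem of Mouhot and Villani \cite{MV} for very smooth data. The physical effects of trapped and reflected particles go back to O'Neil \cite{ON} and Karpman \cite{Ka}.

\section{Preliminaries}\label{secPre}

Let $f=f(s)\ge0$ be a function of one variable. Put $\bar e=\int e(f(s),s)\,ds$, and for $y>0$ put
\[
\xi_y=\one_{f>y}-\one_{\mu>y},\qquad e_y=\int\Big|\frac{s^2}2-\Gamma(y)\Big||\xi_y|\,ds.
\]
Then $f-\mu=\int_0^\infty\xi_y\,dy$, $|f-\mu|=\int_0^\infty|\xi_y|\,dy$ and $\bar e=\int_0^\infty e_y\,dy$.

\begin{lemma}\label{lemLayer}
With $r=r(y)$, we have
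\begin{gather}
\int|s^2-r^2||\xi_y|\,ds\le2e_y,\qquad r\Big(\int|\xi_y|\,ds\Big)^2\le16e_y,\label{layer}\\
\int|s||f-\mu|\,ds\le C\,\bar e^{1/2}\Big(1+\int f\,ds\Big)^{1/2},\label{moment}\\
\int_{|s|\ge b+d}|s||f-\mu|\,ds\le C\big(\bar e+\sqrt{\vartheta\bar e}\big).\label{tail}
\end{gather}
The constants depend only on $b$ and $d$.
\end{lemma}

\begin{proof}
The first inequality in \eqref{layer} follows from the definition of $\Gamma$. The set $\{||s|-r|\le h\}$ has measure at most $4h$. Hence $\int||s|-r||\xi_y|\,ds\ge\frac18(\int|\xi_y|\,ds)^2$, and the second inequality follows from $|s^2-r^2|\ge r||s|-r|$.

Since $|s|\le|s^2-r^2|^{1/2}+r$, we get
\[
\int|s||\xi_y|\,ds\le\Big(2e_y\int|\xi_y|\,ds\Big)^{1/2}+4\sqrt{re_y}.
\]
Integrate in $y$ and use $\int_0^\infty2r\,dy=1$ to obtain \eqref{moment}.

If $r\le b$, then $d|s|\le s^2-r^2$ for $|s|\ge b+d$, so these levels contribute at most $2\bar e/d$ to \eqref{tail}. If $r>b$, then $y<\mu(b)$ and $\int|s||\xi_y|\,ds\le2e_y/b+4\sqrt{re_y}$. Since $\int_0^{\mu(b)}2r\,dy=\vartheta$, we obtain \eqref{tail}.
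\end{proof}

\begin{lemma}\label{lemField}
If $\CE\le M\eps^{3/2}$ and $\eps$ is small, then at all times
\[
\|\phi\|_{L^\infty}\lesssim\eps^{3/4},\qquad \|\pa_x\phi\|_{L^\infty}\lesssim\eps^{1/2},\qquad \sup_x\int_x^{x+1}\rho\lesssim1.
\]
\end{lemma}

\begin{proof}
The first bound is Sobolev's inequality. The third follows from $K*\rho=1+\phi\le2$. Also $\pa_x^2\phi=1+\phi-\rho\le2$. So if $|\pa_x\phi(x_0)|=h$, then $|\pa_x\phi|\ge h/2$ on an interval of length $h/4$ on one side of $x_0$. Thus $h^3\le16\|\pa_x\phi\|_{L^2}^2\le32\CE$.
\end{proof}

For the approximate solution we use the envelope $\omega(t,x)=\sum_{j\le5}|\pa_X^jU(\tau,X)|$ and the residual
\[
R=\pa_tu+u\pa_xu+\pa_x\bar\phi.
\]

\begin{lemma}\label{lemApp}
Under the assumptions of Theorem \ref{thmKdV}, the following hold with constants independent of $\mu$.
\begin{itemize}
\item[(1)] $2/c\le I_2\lesssim1$ and $3/c^2\le I_3\lesssim1$. Also $\omega\lesssim1$ and $\int\omega^2(1+\rho)\,dx\lesssim\eps^{-1/2}$.
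\item[(2)] The density $\bar\rho=\int\bar f\,dv$ satisfies $\bar\rho-1=\bar\phi-\pa_x^2\bar\phi$.
\item[(3)] $|R|+|\pa_sR|\lesssim\omega\,(\eps^{7/2}+\eps^{3/2}\one_{|s|\ge b+d})$.
\item[(4)] With $\bar j=\int v\bar f\,dv$, we have $\pa_t\bar\rho+\pa_x\bar j=S$, where $|S|\lesssim\eps^{3/2}(\eps^2+\vartheta)\,\omega$.
\item[(5)] The energy of $\bar f$ is $O(\eps^{3/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The upper bounds on $I_n$ are clear from \eqref{In}. Writing $\mu=\int_0^\infty\one_{|s|<r(y)}dy$ gives
\[
I_n=\int_0^\infty\chi(r)\big\{(c-r)^{-n}-(c+r)^{-n}\big\}\,dy.
\]
The bracket is at least $nc^{1-n}$ times its value for $n=1$, and $I_1=1$. This proves the lower bounds, so $U$ is bounded in $H^6$. By Lemma \ref{lemField},
\[
\int\omega^2(1+\rho)\,dx\lesssim\sum_{n\in\mathbb Z}\sup_{[n,n+1]}\omega^2\lesssim\|\omega\|_{H^1(dx)}^2\lesssim\eps^{-1/2}.
\]

(2) We have $\bar\rho=\int\mu\,\pa_su\,ds=1+\eps I_1U+\eps^2(I_2Y+\frac12I_3U^2)$. Now use \eqref{disp}.

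(3) Since $\pa_t=\eps^{3/2}\pa_\tau-c\eps^{1/2}\pa_X$,
\[
\eps^{-1/2}R=\chi\big\{(s-c)p_X+\eps U_X+\eps p_\tau+pp_X\big\}+(1-\chi)\eps U_X+(\chi^2-\chi)pp_X.
\]
By \eqref{defp} and $U_\tau=Y_X$, the terms of order $\eps$ and $\eps^2$ in the braces cancel. What remains there is $O(\eps^3\omega)$, together with its $s$-derivative. The last two terms vanish for $|s|\le b+d$.

(4) We have $\bar j=\int\mu\,u\,\pa_su\,ds$, so $S=\int\mu\,\pa_sR\,ds$. Use (3) and $\int_{|s|\ge b}\mu\le\vartheta$.

(5) Let $q=\chi p$. For $y<\mu(0)$, the set $\{\bar f>y\}$ is the interval $(-r+q(-r),r+q(r))$. Therefore
\[
e_y=\frac r2\big(q(r)^2+q(-r)^2\big)+\frac16\big(q(r)^3-q(-r)^3\big)\lesssim r\eps^2\omega^2.
\]
For $y\ge\mu(0)$ we have $e_y=0$. Integrate in $y$ and $x$, and add $\|\bar\phi\|_{H^1}^2\lesssim\eps^{3/2}$.
\end{proof}

Finally we need the dispersion function
\[
D(\zeta)=1-\int\frac{\mu'(v)}{v-\zeta}\,dv,\qquad \operatorname{Im}\zeta>0.
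\]

\begin{lemma}\label{lemD}
If $\mu$ is regular, then $D$ extends to a uniformly continuous function on $\operatorname{Im}\zeta\ge0$. If in addition $\Sigma<1$, then $\inf_\R|D|>0$.

If $\mu$ is a Maxwellian with $T\le1$, then $|D'|\lesssim T^{-3/2}$, and $D(z)=1-z^{-2}+O(T)$ for $z\in[\frac12,2]$. Moreover, for $0<\kappa<\frac18$ there is $c_\kappa>0$, independent of $T$, such that for real $z$
\begin{equation}\label{Dlow}
|D(z)|\ge c_\kappa\quad\text{if }||z|-1|\ge\kappa,\qquad |D(z)|\ge c_\kappa e^{-(1+\kappa)^2/2T}\quad\text{if }||z|-1|\le\kappa.
\end{equation}
\end{lemma}

\begin{proof}
We have $D(\zeta)=1-i\int_0^\infty e^{i\zeta t}\widehat{\mu'}(t)\,dt$, and $\widehat{\mu'}\in L^1$ because $\mu'\in H^1$. So $D$ is uniformly continuous and tends to $1$ at infinity. On the real axis $\operatorname{Im}D=-\pi\mu'$, which is nonzero for $0<|z|<b$. Also $D(0)>1$, and $D(z)\ge1-\Sigma$ for $|z|\ge b$. This proves the first part.

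For the Maxwellian, $D(\zeta)=1+T^{-1}W(\zeta/\sqrt T)$, where
\[
W(\xi)=\frac1{\sqrt{2\pi}}\int\frac{w\,e^{-w^2/2}}{w-\xi}\,dw.
\]
The derivative $W'$ is bounded. On the real axis $W$ has no zero, and $W(\xi)=-\xi^{-2}+O(\xi^{-4})$ at infinity. This gives the bound on $D'$ and the expansion of $D$. The second bound in \eqref{Dlow} follows from $|D|\ge\pi|\mu'|$.

For the first bound, choose $L$ such that $|\xi^2W+1|\le\kappa/2$ for $|\xi|\ge L$. If $|z|\ge L\sqrt T$ and $||z|-1|\ge\kappa$, then $|D(z)|\ge\frac12|1-z^{-2}|$. If $|z|\le L\sqrt T$, then $|D(z)|\ge T^{-1}\min_{[-L,L]}|W|-1$, which is at least $1$ for $T\le T_0(\kappa)$. For $T\in[T_0,1]$ we use the first part and compactness.
\end{proof}

\section{Energy estimates and the KdV limit}\label{secEnergy}

We work under the assumptions of Theorem \ref{thmKdV}. Let $v_0(t,x)=u(t,x,0)$ be the velocity at the maximum of $\bar f$. Define the weight
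\begin{equation}\label{defa}
a(t,x,v)=\frac{v-v_0}{V\pa_vV}=\alpha(t,x,V),\qquad \alpha(t,x,s)=\pa_su(s)\,\frac{u(s)-u(0)}{s}.
\end{equation}
The function $\alpha$ is smooth in $s$, and it equals $1-v_0/s$ for $|s|\ge b+2d$. Therefore
\begin{equation}\label{abound}
|\alpha-1|+|\pa_s\alpha|\lesssim\eps,\qquad |\pa_t\alpha|+|\pa_x\alpha|\lesssim\eps^{3/2}\langle s\rangle^{-1}.
\end{equation}
In particular the functional
\[
\CH_a=\iint a\,e(f,V)\,dv\,dx+\frac12\|\tphi\|_{H^1}^2
\]
is comparable to $\CH$.

Both are bounded on bounded time intervals. Indeed, \eqref{dse} and the monotonicity of $\mu$ give
\[
|e(f,V)-e(f,v)|\lesssim\eps\omega\,(|v|+\eps\omega)\big(|f-\mu|+|\bar f-\mu|\big).
\]
The right side is integrable by \eqref{moment}, since $\rho$ is bounded and $\CE$ is finite.

\begin{lemma}\label{lemId}
Let $\mathcal D=\pa_t+v\pa_x-\pa_x\phi\,\pa_v$. With $R$ evaluated at $s=V$,
\begin{equation}\label{identity}
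\frac{d}{dt}\CH_a=\iint e(f,V)\,\mathcal Da-\iint(v-v_0)R\,(f-\bar f)-\frac12\int\pa_xv_0\,\big(\tphi^2-(\pa_x\tphi)^2\big)-\int\tphi\,S.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $V(t,x,u(t,x,s))=s$ gives
\begin{equation}\label{DV}
\mathcal DV=-\pa_vV\,(R+\pa_x\tphi).
\end{equation}
Since $f$ is constant along characteristics, \eqref{dse} and \eqref{defa} yield
\[
\mathcal D\big(a\,e(f,V)\big)=e(f,V)\,\mathcal Da-(v-v_0)(R+\pa_x\tphi)(f-\bar f).
\]
The right side is integrable, by \eqref{abound} and by \eqref{moment} in the variable $s=V$. The flow preserves Lebesgue measure, so we may integrate over phase space. Put $\widetilde\rho=\rho-\bar\rho$ and $\widetilde j=\int v(f-\bar f)\,dv$. The term containing $\pa_x\tphi$ becomes
\[
-\int\widetilde j\,\pa_x\tphi\,dx+\int v_0\,\widetilde\rho\,\pa_x\tphi\,dx.
\]
By Lemma \ref{lemApp}, $\widetilde\rho=\tphi-\pa_x^2\tphi$ and $\pa_t\widetilde\rho=-\pa_x\widetilde j-S$. Hence
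\[
\frac12\frac d{dt}\|\tphi\|_{H^1}^2=\int\widetilde j\,\pa_x\tphi\,dx-\int\tphi\,S\,dx,\qquad \widetilde\rho\,\pa_x\tphi=\frac12\pa_x\big(\tphi^2-(\pa_x\tphi)^2\big).
\]
The two terms with $\widetilde j$ cancel, and an integration by parts gives \eqref{identity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmKdV}]
We estimate the four terms of \eqref{identity}. By \eqref{abound}, \eqref{DV} and Lemma \ref{lemField},
\[
|\mathcal Da|\le|\pa_t\alpha|+|v\pa_x\alpha|+|\pa_s\alpha||\mathcal DV|\lesssim\eps^{3/2}+\eps\big(|R|+\|\pa_x\tphi\|_{L^\infty}\big)\lesssim\eps^{3/2}.
\]
Also $|\pa_xv_0|\lesssim\eps^{3/2}$. So the first and third terms are $O(\eps^{3/2}\CH)$.

In the second term we change variables by $v=u(t,x,s)$. Then $\bar f=\mu(s)$, $|v-v_0|\le2|s|$ and $\frac12\le\pa_su\le2$. Write $\bar e=\int e(f,s)\,ds$. Lemmas \ref{lemLayer} and \ref{lemApp} bound this term by
\[
C\int\omega\Big\{\eps^{7/2}\sqrt{\bar e\,(1+\rho)}+\eps^{3/2}\big(\bar e+\sqrt{\vartheta\bar e}\big)\Big\}dx\lesssim\eps^{3/2}\CH+\eps^{5/4}(\eps^2+\sqrt\vartheta)\sqrt{\CH}.
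\]
The fourth term obeys the same bound, by Lemma \ref{lemApp}(4) and $\vartheta\le1$.

Thus $h=\eps^{-3/2}\CH_a$ satisfies
\[
\frac{dh}{d\tau}\le Ch+C\Big(\eps+\frac{\sqrt\vartheta}\eps\Big)\sqrt h.
\]
Gronwall's inequality gives the second inequality in \eqref{mainest}. The first is a change of scale.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMax}]
Choose $b<1$ with $b^2/(4\theta)-1>\gamma$, and put $d=(1-b)/4$. Taylor expansion at $s=0$ in \eqref{In} gives
\begin{equation}\label{I1exp}
I_1(c)=c^{-2}+3Tc^{-4}+O(T^2),\qquad c\in[b+3d,2].
\end{equation}
So $I_1=1$ has a root with $c^2=1+3T+O(T^2)$. Finally $\vartheta\lesssim T^{-1/2}e^{-b^2/2T}\lesssim\eps^{2+2\gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corFix}]
For $b<\infty$, the function $c\mapsto\int-\mu'(s)(c-s)^{-1}ds$ decreases strictly from $\Sigma$ to $0$ on $[b,\infty)$. If $\Sigma>1$, it equals $1$ at exactly one $c>b$. Apply Theorem \ref{thmKdV} with $d=(c-b)/3$. The case $\Sigma<1$ is Theorem \ref{thmDamp}(ii), proved next.
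\end{proof}

\section{Landau damping of long waves}\label{secDamp}

This section proves Theorem \ref{thmDamp}. In case (ii) the constants may depend on $\mu$, and powers of $T$ can be ignored.

\subsection{Reduction to a space-time estimate}
Let $P_N$ be the Fourier projection onto $N^{-1}\le|\cdot|\le N$ in the variable $X$. Since $\|\Phi\|_{L^2}^2\le2M$,
\[
\|g*\Phi\|_{L^\infty}\le\|g\|_{L^2}\|P_N\Phi\|_{L^2}+\sqrt{2M}\,\|(1-P_N)g\|_{L^2}.
\]
So it suffices to show that the time average of $\|P_N\Phi\|_{L^2}^2$ tends to zero for each fixed $N$. From now on constants may depend on $N$, but not on $t_0$.

Let $\beta(t)=\beta_0(\eps(t-t_0))$, where $\beta_0\in C_c^\infty(\R)$ equals $1$ on $[0,1]$. For a function $G(t,x)$ define
\[
\widehat G(\lambda,k)=\iint e^{i(\lambda t-kx)}\beta G\,dt\,dx,\qquad z=\frac\lambda k.
\]
Let $\Omega=\{(\lambda,k):N^{-1}\eps^{1/2}\le|k|\le N\eps^{1/2}\}$. For $\Omega'\subset\Omega$ put $[\,\cdot\,]_{\Omega'}=\eps^{-1/4}\|\cdot\|_{L^2(\Omega')}$. By Plancherel's theorem, our aim is to prove
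\begin{equation}\label{aim}
[\widehat\phi]_\Omega\to0.
\end{equation}
We use two rules, which also hold for functions with values in a Hilbert space:
\begin{equation}\label{rules}
[\widehat G]_\Omega\lesssim\eps^{-3/4}\sup_t\|G\|_{L^2_x},\qquad [\widehat G]_\Omega\lesssim\eps^{-1/2}\sup_t\|G\|_{L^1_x}.
\end{equation}
The first is Plancherel's theorem. The second uses Plancherel's theorem in $t$ and the length of the $k$-range.

Suppose that a function $H(t,x,v)$ satisfies
\begin{equation}\label{eqH}
(\pa_t+v\pa_x)H=\pa_x\phi\,\mu'+\pa_xS_1+S_2+\pa_vS_3,\qquad \rho-1=\int H\,dv+S_0.
\end{equation}
Let $\delta\ge\eps^{1/2}$ be a constant and put $\zeta=z+i\delta$. Transform \eqref{eqH}, divide by $ik$, subtract $i\delta\widehat H$ from both sides, and test against $(v-\zeta)^{-1}$. Since $\rho-1=\phi-\pa_x^2\phi$, we obtain
\begin{equation}\label{resolvent}
(D(\zeta)+k^2)\,\widehat\phi=\widehat S_0+\int\frac{H^*-i\delta\widehat H}{v-\zeta}\,dv+\int\frac{\widehat S_1+(ik)^{-1}\widehat S_2}{v-\zeta}\,dv+\frac1{ik}\int\frac{\widehat S_3}{(v-\zeta)^2}\,dv.
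\end{equation}
Here $ikH^*$ is the transform of $H$ with $\beta'$ in place of $\beta$. Because $|\beta'/k|\lesssim\eps^{1/2}\le\delta$ on $\Omega$, the term $H^*$ obeys the same bounds as $\delta\widehat H$.

\subsection{Estimates away from the sound speed}
On $(0,M\mu(0))$ we have $\Gamma'\le-c'T^{3/2}$ for some $c'>0$. In case (i) this follows from $\Gamma'=-T/y$. In case (ii) it follows from $\Gamma'(\mu(s))=s/\mu'(s)$ and $|\mu'(s)|\le|s|\,\|\mu''\|_{L^\infty}$. Since $f\le M\mu(0)$, \eqref{defe} gives
\begin{equation}\label{L2}
(f-\mu)^2\lesssim T^{-3/2}e(f,v).
\end{equation}

Take $H=f-\mu$, $S_3=\pa_x\phi\,H$ and $S_0=S_1=S_2=0$. Then
\[
\|H\|_{L^2_{x,v}}\lesssim T^{-3/4}\eps^{3/4},\qquad \|S_3\|_{L^1_xL^2_v}\lesssim T^{-3/4}\eps^{3/2}.
\]
Apply the Cauchy-Schwarz inequality in $v$ to \eqref{resolvent}, and use \eqref{rules}. With $\delta=\eps^{1/4}$ we get
\[
\big[(D(\zeta)+k^2)\widehat\phi\big]_\Omega\lesssim T^{-3/4}\big(\delta^{1/2}+\eps^{1/2}\delta^{-3/2}\big)\lesssim T^{-3/4}\eps^{1/8}.
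\]

In case (ii), Lemma \ref{lemD} bounds $|D(\zeta)+k^2|$ from below on $\Omega$, and \eqref{aim} follows.

In case (i), fix $\kappa\in(0,\frac18)$ with $1+8\kappa<\theta$. Recall that $T^{-1}\le\log(1/\eps)$. Lemma \ref{lemD} gives $|D(\zeta)+k^2|\ge c_\kappa/2$ when $||z|-1|\ge\kappa$ and $\eps$ is small. It remains to treat the region
\[
\Omega_*=\Omega\cap\{||z|-1|\le\kappa\}.
\]

\subsection{Estimates near the sound speed}
We make another choice of $H$, treating high and low levels of $f$ separately. Let $y_0=\mu(\frac14)$. The quantities $\xi_y,e_y,\bar e$ of Section \ref{secPre} now refer to $f(t,x,\cdot)$.

\emph{High levels.} Put
\[
F=(f-y_0)_+-(\mu-y_0)_+=\int_{y_0}^\infty\xi_y\,dy.
\]
Since $(f-y_0)_+$ solves the Vlasov equation,
\[
(\pa_t+v\pa_x)F=\pa_x\phi\,\big(\mu'\one_{|v|<1/4}+\pa_vF\big).
\]
We have $|F|\le|f-\mu|$. Since $r\le\frac14$ for these levels, \eqref{layer} also gives $\int_{|v|\ge3/8}|F|\,dv\lesssim\bar e$. Let $0\le\eta\le1$ be smooth, equal to $1$ for $|v|\le\frac38$, and supported in $|v|\le\frac12$.

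\emph{Low levels.} Let $0\le\eta_+\le1$ be smooth, equal to $0$ for $v\le-\frac18$ and to $1$ for $v\ge\frac18$. Put $\eta_-=1-\eta_+$. For $|s|>\frac14$, let $\pm$ be the sign of $s$, let $y=\mu(s)$, and define
\[
h(s)=\int\eta_\pm\xi_y\,dv,\qquad m(s)=\int(v-s)\,\eta_\pm\xi_y\,dv,\qquad n(s)=\int\eta_\pm'\xi_y\,dv.
\]
Set $h=m=n=0$ for $|s|\le\frac14$. The function $\one_{f>y}$ solves the Vlasov equation. Testing that equation against $\eta_\pm$ gives
\[
(\pa_t+s\pa_x)h=\mp\pa_x\phi-\pa_xm-\pa_x\phi\,n,\qquad |s|>\tfrac14.
\]
On the support of $\eta_\pm$ we have $|v+s|\ge\frac18$. On the support of $\eta_\pm'$ we have $s^2-v^2\ge\frac3{64}$. So \eqref{layer} gives
\[
h^2+|m|+|n|\lesssim e_{\mu(s)}.
\]
By the change of variable $y=\mu(s)$,
\[
\int|\mu'|\,h\,ds=\int_0^{y_0}\!\!\int\xi_y\,dv\,dy,\qquad \int_{|s|>1/4}|\mu'|\,e_{\mu(s)}\,ds\le2\bar e.
\]

\emph{The combined unknown.} Rename $s$ as $v$. Then \eqref{eqH} holds with
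\begin{gather*}
H=\eta F+|\mu'|h,\qquad S_0=\int(1-\eta)F\,dv,\qquad S_1=-|\mu'|m,\\
S_2=-\pa_x\phi\,(\eta'F+|\mu'|n),\qquad S_3=\pa_x\phi\,\eta F.
\end{gather*}
Put $w=|\mu'|+T^{-3/2}\one_{|v|\le1/2}$. The bounds above, \eqref{L2} and Lemma \ref{lemField} give
\begin{gather*}
\|w^{-1/2}H\|_{L^2_{x,v}}\lesssim\eps^{3/4},\qquad \|S_3\|_{L^1_xL^2_v}\lesssim T^{-3/4}\eps^{3/2},\\
\|S_0\|_{L^1_x}+\|S_1\|_{L^1_{x,v}}+\eps^{-1/2}\|S_2\|_{L^1_{x,v}}\lesssim\eps^{3/2}.
\end{gather*}

Now take $\delta=\eps^{1/2}$ and write $\Lambda=e^{-1/2T}$. We bound the four terms of \eqref{resolvent} in $[\,\cdot\,]_{\Omega_*}$.

The first term is $O(\eps)$ by \eqref{rules}.

For the second term, split the $v$-integral at $|v|=1-2\kappa$. On $\Omega_*$ this gives
\[
\delta^2\int\frac{w\,dv}{|v-\zeta|^2}\lesssim T^{-3/2}\big(\delta\Lambda^{(1-2\kappa)^2}+\delta^2\big).
\]
By the Cauchy-Schwarz inequality, the second term is $O\big(T^{-3/4}(\eps^{1/4}\Lambda^{(1-2\kappa)^2/2}+\eps^{1/2})\big)$.

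For the third term, fix $k$. The multiplier $(v-\lambda/k-i\delta)^{-1}$ acts by convolution in $t$. Its kernel has modulus at most $|k|e^{-\delta|kt|}$, for every $v$. By Young's inequality, the operator that applies this multiplier and integrates in $v$ maps $L^2_tL^1_v$ to $L^2_t$ with norm at most $2/\delta$. Arguing as for the second rule in \eqref{rules}, we find that the third term is $O(\eps/\delta)=O(\eps^{1/2})$.

In the fourth term, $|v-\zeta|\ge\frac38$ on the support of $S_3$. So this term is $O(T^{-3/4}\eps^{1/2})$.

We have $\Lambda\ge\eps^{1/(2\theta)}$ and $(1+\kappa)^2<1+8\kappa<\theta$. Hence, for small $\eps$, Lemma \ref{lemD} gives $|D(\zeta)+k^2|\gtrsim\Lambda^{(1+\kappa)^2}$ on $\Omega_*$. Altogether,
\[
[\widehat\phi]_{\Omega_*}\lesssim T^{-3/4}\Big(\eps^{1/2}\Lambda^{-(1+8\kappa)}+\eps^{1/4}\Lambda^{-(1+8\kappa)/2}\Big)\lesssim\big(\log\tfrac1\eps\big)^{3/4}\,\eps^{\frac14\left(1-\frac{1+8\kappa}\theta\right)}.
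\]
The right side tends to zero. This proves \eqref{aim}, and with it Theorem \ref{thmDamp}. \qed

\section{Waves with trapped ions}\label{secTrap}

This section proves Theorem \ref{thmTrap}. Powers of $T$ are $\eps^{o(1)}$. By Lemma \ref{lemD}, $\operatorname{Re}D$ has a real zero $c_0=1+O(T)$. Put $c_*=c_0+\sigma\eps$. Then
\begin{equation}\label{sizes}
|\operatorname{Re}D(c_*)|\le\eps^{1+o(1)},\qquad \mu(c_*)=\eps^{\frac1{2\theta}+o(1)},\qquad \frac12<\frac{b^2}{2\theta}<\frac1{2\theta}<\frac32.
\end{equation}
The speed $c$ used in $\bar f$ is also $1+O(T)$, by \eqref{I1exp}.

\subsection{Construction}
Let $\psi=-\phi$, with $\phi$ given by \eqref{trapwave}. Then $0<\psi\le A\eps$ and
\[
\pa_x^2\psi=4\ell^2\eps\psi-6\ell^2A^{-1}\psi^2.
\]
With $w=v-c_*$, define
\[
f=\begin{cases}\mu(V_*),\quad V_*=c_*+\operatorname{sgn}(w)\sqrt{w^2-2\psi},&\text{if }w^2>2\psi,\\[1mm] \mu(c_*)+B(\psi-w^2/2),&\text{if }w^2\le2\psi.\end{cases}
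\]
Along characteristics, $w^2/2-\psi$ is constant, and so is the sign of $w$ in the first region. Hence $f$ solves the Vlasov equation for any function $B$.

Substituting $y=V_*-c_*$ and integrating by parts, we find
\[
\rho=\rho_0(\psi)+\sqrt2\int_0^\psi\frac{B(E)\,dE}{\sqrt{\psi-E}},\qquad \rho_0(\psi)=-\int\mu'(c_*+y)\operatorname{sgn}(y)\sqrt{y^2+2\psi}\,dy.
\]
The Poisson equation requires $\rho=1-\psi+\pa_x^2\psi$. Put
\[
Z(\psi)=1-\psi+4\ell^2\eps\psi-6\ell^2A^{-1}\psi^2-\rho_0(\psi).
\]
Since $\rho_0(0)=1$, we have $Z(0)=0$. By Abel's inversion formula, the Poisson equation holds if
\[
B(E)=\frac1{\sqrt2\,\pi}\int_0^E\frac{Z'(\psi)\,d\psi}{\sqrt{E-\psi}}.
\]

To bound $Z'$, note that $\rho_0'(0)=\operatorname{Re}D(c_*)-1$ and
\[
\rho_0'(\psi)-\rho_0'(0)=\int_0^\infty\big\{\mu'(c_*+y)-\mu'(c_*-y)\big\}\Big(\frac1y-\frac1{\sqrt{y^2+2\psi}}\Big)dy.
\]
The last factor is at most $\min(y^{-1},\psi y^{-3})$. The part $y\le d$ is therefore bounded by $C\sqrt\psi\,\sup_{|v|\ge b}|\mu''|$, which is $O(\eps)$ by \eqref{sizes}. The part $y\ge d$ is bounded by $C\psi\|\mu'\|_{L^1}\le\eps^{1+o(1)}$. Hence, on $[0,A\eps]$,
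\[
|Z'|\le\eps^{1+o(1)},\qquad |B|\le\eps^{3/2+o(1)}\ll\mu(c_*).
\]
So $0<f\le\mu(0)$, and $f$ is a solution of \eqref{VP} with Gaussian decay in $v$.

\subsection{Energy estimates}
At $t=0$ we have $\phi=\bar\phi$, so only the entropy contributes to $\CH(0)$. We use the inequality $e(f,V)\le T(f-\bar f)^2/\bar f$.

In the region $w^2>2\psi$ we have $|V_*-v|\le2\psi/|w|\le\sqrt{2\psi}$. Hence $|V_*^2-v^2|+|V^2-v^2|\lesssim\eps^{1/2}\ll T$, and therefore
\begin{equation}\label{pass}
e(f,V)\lesssim T^{-1}\mu(v)\,(V+V_*)^2(V-V_*)^2.
\end{equation}
We distinguish three parts of phase space.

\emph{Slow ions, $|v|\le b$.} Here
\[
V=v+\frac\psi{c-v}+O(\eps^2\omega),\qquad V_*=v+\frac\psi{c_*-v}+O(\psi^2),
\]
so $|V-V_*|\lesssim\eps T\omega$. Also $T^{-1}\int\mu\,(v^2+\eps^2)\,dv\lesssim1$. By \eqref{pass}, this part contributes $O(T^2\eps^{3/2})$.

\emph{Fast passing ions, $|v|>b$ and $w^2>2\psi$.} Here $|V-V_*|\lesssim\eps\omega+\psi/|w|$. Since $\int_{w^2>2\psi}\psi^2w^{-2}dw\lesssim\psi^{3/2}$, the contribution is at most
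\[
\eps^{\frac{b^2}{2\theta}+o(1)}\int(\eps^2\omega^2+\psi^{3/2})\,dx\le\eps^{1+\frac{b^2}{2\theta}+o(1)}.
\]

\emph{Trapped ions, $w^2\le2\psi$.} This region has area $2\int\sqrt{2\psi}\,dx=O(1)$. In it, $\bar f=\mu(v)\sim\mu(c_*)$ and
\[
|f-\bar f|\le\eps^{3/2+o(1)}+\eps^{1/2+o(1)}\mu(c_*).
\]
The contribution is at most $\eps^{3-\frac1{2\theta}+o(1)}+\eps^{1+\frac1{2\theta}+o(1)}$.

By \eqref{sizes}, all three contributions are $o(\eps^{3/2})$. Thus $\CH(0)=o(\eps^{3/2})$.

The same computation with $v$ in place of $V$ bounds $\CE$. The only change is for slow ions, where now $|v-V_*|\lesssim\psi$. They contribute $O(\eps^{3/2})$, as does $\|\phi\|_{H^1}^2$. This proves Theorem \ref{thmTrap}. \qed

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{propCauchy}]
By reversibility it suffices to work on an interval $[0,t_1]$.

\emph{Existence and uniqueness.} Given a continuous field $E$ that is bounded and Lipschitz in $x$, transport $f_0$ along its characteristics. With $L(t)=\int_0^t\|E\|_{L^\infty}$, we have $f\lesssim\langle(|v|-L)_+\rangle^{-6}$, and so $\rho\lesssim1+L$. The new field $\widetilde E=-K'*\rho$ is continuous and satisfies $\|\widetilde E(t)\|_{W^{1,\infty}}\le C_0(1+L(t))$. Hence the map $E\mapsto\widetilde E$ preserves the bound $\|E(t)\|_{W^{1,\infty}}\le C_0e^{C_0t}$.

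Let $E_1,E_2$ be two such fields, with particle positions $X_1,X_2$. We have $\widetilde E_i(t,x)=-\iint K'(x-X_i(t))f_0$, and $K''$ is a finite measure. Therefore
\[
\|\widetilde E_1(t)-\widetilde E_2(t)\|_{L^\infty}\lesssim\|\rho_1(t)\|_{L^\infty}\sup|X_1(t)-X_2(t)|\lesssim\int_0^t\|E_1-E_2\|_{L^\infty}.
\]
Picard iteration gives existence, and the same estimate gives uniqueness.

\emph{Conservation of energy.} Write $e=e(f,v)$, $\bar e=\int e\,dv$ and $j=\int vf\,dv$. By \eqref{dse}, $\mathcal De=-\pa_x\phi\,v(f-\mu)$. Together with $\pa_t\phi=-\pa_xK*j$, this gives
\[
\pa_t\Big(\bar e+\frac{\phi^2+(\pa_x\phi)^2}2\Big)+\pa_x\Big(\int ve\,dv+\phi\,K*j\Big)=0.
\]
For $0<\kappa\le\frac12$, let $\CE_\kappa$ be the energy with the weight $e^{-\kappa\langle x\rangle}$. By \eqref{defe}, $e\lesssim\langle v\rangle^{-4}$ on $[0,t_1]$. So $\CE_\kappa$ is finite, and
\[
\int|v|e\,dv\le\kappa^{-1/2}\bar e+\kappa^{1/2}\int v^2e\,dv\lesssim\kappa^{-1/2}\bar e+\kappa^{1/2}.
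\]
By \eqref{moment}, $j^2\lesssim\bar e$. Convolution with $K$ is bounded on the weighted $L^2$ space, uniformly in $\kappa$. Hence $|\frac d{dt}\CE_\kappa|\lesssim\kappa^{1/2}(\CE_\kappa+1)$. Letting $\kappa\to0$ gives $\CE(t)=\CE(0)$.
\end{proof}

\end{document}
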